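# Linear-size sparsifiers for hypergraph cuts, cut gadgets and sums of norms

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every weighted hypergraph on $n$ vertices has a $(1\pm\varepsilon)$ cut sparsifier with $O(n/\varepsilon^2)$ hyperedges. This is optimal. The same bound holds for all symmetric submodular splitting functions and for every sum of seminorms on $\mathbb R^n$. For directed hypergraphs, and for the larger class of splitting functions modelled by the cut gadgets of Veldt, Benson and Kleinberg, the optimal size is $\Theta(n^2/\varepsilon^2)$. The proofs use a new criterion for sparsifiability that loses no logarithmic factor. It also gives optimal sparsifiers for weighted set systems, and embeds every $n$-dimensional subspace of $L_p$, $0<p\le2$, into $\ell_p^{O(n/\varepsilon^2)}$.

## 1. Introduction

Let $f_1,\dots,f_m:X\to[0,\infty)$, let $F=\sum_e f_e$, and let $0<\varepsilon<1$. An **$\varepsilon$-sparsifier** is a vector $w\in[0,\infty)^m$ such that

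$$(1-\varepsilon)F(x)\le\sum_e w_ef_e(x)\le(1+\varepsilon)F(x)\qquad\text{for all }x\in X.$$

Its **size** is its number of nonzero entries. All implied constants in our results are absolute.

Graph cuts have sparsifiers of size $O(n/\varepsilon^2)$ [BSS12], which is optimal for $\varepsilon>n^{-1/2}$ [ACK+16]. For hypergraphs the best known bound has been $O(n\log n/\varepsilon^2)$ [CKN20]. We remove the logarithm.

We use the framework of Veldt, Benson and Kleinberg [VBK20]. Each hyperedge $e\subseteq V$ has a *splitting function* $g_e:2^e\to[0,\infty)$ with $g_e(\emptyset)=0$, into which its weight is absorbed. We take $X=2^V$ and $f_e(S)=g_e(S\cap e)$. An ordinary hyperedge pays its weight whenever it is split. A directed hyperedge pays its weight when its tail meets $S$ and its head meets $V\setminus S$.

The key idea of [VBK20] is to model a splitting function by a **gadget**. This is a capacitated directed graph on $e$ and some auxiliary vertices such that

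$$g_e(S)=\min\{\text{capacity of the arcs leaving }T:\ T\cap e=S\}.\tag{1}$$

They prove that every submodular cardinality-based splitting function vanishing on $\emptyset$ and $e$ has a gadget, whether or not it is symmetric. They use gadgets to compute minimum cuts and do not consider sparsification.

Sparsifying the union of the gadgets as a graph does not help, because it can have more than $m$ vertices. We show instead that minimizing out the auxiliary vertices turns each gadget into a seminorm, on a space that depends only on $V$. We then sparsify sums of seminorms optimally.

### Results

**Theorem 1 (hypergraphs).** Let $|V|=n$.

- **(a)** If each splitting function is submodular, and is either symmetric ($g_e(S)=g_e(e\setminus S)$) or monotone, there is an $\varepsilon$-sparsifier of size $O(n/\varepsilon^2)$. This includes ordinary hypergraphs.
- **(b)** If each splitting function has a gadget, there is an $\varepsilon$-sparsifier of size $O(n^2/\varepsilon^2)$, regardless of the number of auxiliary vertices. This includes directed hypergraphs.
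- **(c)** If $n=3k$ and $k^{-1/2}\le\varepsilon\le1/64$, some directed hypergraph with three vertices per hyperedge requires size $\Omega(n^2/\varepsilon^2)$.

**Theorem 2 (sums of norms).** Every sum of seminorms on $\mathbb R^n$ has an $\varepsilon$-sparsifier of size $O(n/\varepsilon^2)$.

The *chain length* of a set system $\mathcal C\subseteq2^{[m]}$ is the largest $\ell$ for which there are $e_1,\dots,e_\ell\in[m]$ and $C_1,\dots,C_\ell\in\mathcal C$ with $e_i\in C_i$ for all $i$, and $e_j\notin C_i$ for all $j>i$.

**Theorem 3 (set systems).** If $\mathcal C$ has chain length $\ell$, then for all weights $a_e>0$ the functions $f_e(C)=a_e\mathbf 1[e\in C]$ on $\mathcal C$ have an $\varepsilon$-sparsifier of size $O(\ell/\varepsilon^2)$.

**Theorem 4 (subspaces of $L_p$).** Let $0<p\le2$ and $v_1,\dots,v_m\in\mathbb R^n$. The functions $|\langle v_e,x\rangle|^p$ have an $\varepsilon$-sparsifier of size $O(n/\varepsilon^2)$, uniformly in $p$. Hence every $n$-dimensional subspace of a real $L_p$ space embeds linearly into $\ell_p^{O(n/\varepsilon^2)}$, with $\|\cdot\|_p^p$ preserved within a factor $1\pm\varepsilon$.

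### Previous bounds

The table lists the best earlier bounds known to me.

| Family | Previously | Here |
|---|---|---|
| Hypergraph cuts | $O(n\log n/\varepsilon^2)$ [CKN20] | $\Theta(n/\varepsilon^2)$ |
| Seminorms; symmetric or monotone submodular functions | $O(n\log(n/\varepsilon)\log^{2.5}n/\varepsilon^2)$ [JLLS23, KPS24] | $\Theta(n/\varepsilon^2)$ |
| Directed hypergraphs; gadgets | $O(n^2\log n/\varepsilon^2)$ [KPS24, BCC+26]; $\Omega(n^2/\varepsilon)$ [OST23] | $\Theta(n^2/\varepsilon^2)$ |
| Weighted set systems | $\ell/\varepsilon^2$ times polylogarithmic factors [BG25, BGP26] | $\Theta(\ell/\varepsilon^2)$ |
| $L_p$, $0<p<1$ | Extra logarithmic factors [SZ01, DK26a] | $O(n/\varepsilon^2)$ |
| $L_p$, $1<p<2$ | $O((p-1)^{-2}n/\varepsilon^2)$ [DK26b] | $O(n/\varepsilon^2)$ |

Here $\Theta$ refers to the worst case, for $\varepsilon$ at least of order $n^{-1/2}$ (or $\ell^{-1/2}$). The bound of [BCC+26] covers all nonnegative submodular functions and improves the $O(n^3/\varepsilon^2)$ bound of [KK24].

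Some special cases were already known without logarithms. These include $p=2$ [BSS12], binary linear codes [BKMT26], and $p=1$, due to Reis and Rothvoss [RR26]. The last is Theorem 2 for seminorms of the form $|\langle v,x\rangle|$.

### Method

Section 2 reduces sparsification to bounding a Rademacher average of the *cone* generated by the vectors $(f_e(x))_e$. It uses iterated partial colouring, as in [RR20], and linear programs with sign objectives, in the spirit of [ES18].

Section 3 bounds this average for seminorms. It extends the volume and hypercontractivity argument of [RR26] from segments to arbitrary symmetric convex sets. Section 4 treats gadgets and the lower bound. Section 5 bounds the same average by a different argument and proves Theorems 3 and 4.

### Standard tools

Throughout, $s$ is uniform in $\{\pm1\}^m$.

- **Sauer–Shelah.** A family of sign vectors on at most $m$ coordinates that shatters no set of size greater than $d$ has at most $\sum_{i\le d}\binom mi$ members. Also $\sum_{i\le\alpha m}\binom mi\le2^{H(\alpha)m}$ for $\alpha\le1/2$, where $H$ is binary entropy.
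- **Bounded differences.** If changing one sign changes $R(s)$ by at most $2$, then $\Pr[R\le\mathbb ER-t]\le\exp(-t^2/(2m))$ for $t\ge0$.
- **Hypercontractivity** [OD14]. Let $T_\rho\Phi(s)=\mathbb E\Phi(s')$, where the $s'_e$ are independent signs with means $\rho s_e$. Then $\|T_\rho\Phi\|_2\le\|\Phi\|_{1+\rho^2}$ for $0\le\rho\le1$.
- **Contraction** [LT91, Ch. 4]. If $\psi$ is $L$-Lipschitz and $Q\subset\mathbb R^m$ is bounded, then $\mathbb E\sup_{q\in Q}\sum_es_e\psi(q_e)\le L\,\mathbb E\sup_{q\in Q}\sum_es_eq_e$.
- **VC bound** [Ver18, §8.3]. If $\mathcal H\subseteq2^{[m]}$ has VC dimension at most $d$, then $\mathbb E\max_{H\in\mathcal H}\sum_{e\in H}s_e=O(\sqrt{dm})$.
- **Khintchine.** $\mathbb E|\langle v,s\rangle|\ge\|v\|_2/\sqrt2$.

## 2. A criterion for sparsifiability

Write $f(x)=(f_e(x))_{e\in[m]}$. A **mixture** is a finite sum $u=\sum_j\lambda_jf(x_j)$ with $\lambda_j\ge0$ and $x_j\in X$. The coefficients need not sum to one. Define

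$$\omega(f)=\mathbb E\sup\{\langle s,u\rangle:\ u\text{ is a mixture and }u_e\le1\text{ for all }e\}.$$

The family has **mixture dimension at most $D$** if

$$\omega\big((a_ef_e)_{e\in J}\big)\le\sqrt{D|J|}$$

for every nonempty $J\subseteq[m]$ and all $a_e>0$. This property is preserved by deleting functions, rescaling them, and restricting $X$.

**Theorem 5.** A family of mixture dimension at most $D$, where $D>0$, has an $\varepsilon$-sparsifier of size $O(D/\varepsilon^2)$.

The main step removes a constant fraction of the functions.

**Lemma 6.** Suppose also that $X$ is finite, and put $\delta=160\sqrt{D/m}$. The polytope

$$\mathcal P=\{z\in[-1,1]^m:\ |\langle z,f(x)\rangle|\le\delta F(x)\text{ for all }x\in X\}$$

contains a point with at least $m/40$ coordinates equal to $-1$.

*Proof.* Since $\mathcal P=-\mathcal P$, it suffices to find a point with at least $m/20$ coordinates in $\{\pm1\}$. Suppose there is none.

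*Duality.* Fix $s\in\{\pm1\}^m$ and let $z$ maximize $\langle s,z\rangle$ over $\mathcal P$. Linear programming duality and complementary slackness give mixtures $u^+,u^-$ and a vector $r$ supported on $\{e:|z_e|=1\}$ such that

$$s=u^+-u^-+r,\qquad \delta\sum_e(u_e^++u_e^-)+\|r\|_1=\langle s,z\rangle\le m.$$

The coefficients of $u^\pm$ are the multipliers of the constraints $\pm\langle z,f(x)\rangle\le\delta F(x)$.

At most $m/20$ coordinates have $u_e^++u_e^->20/\delta$, and fewer than $m/20$ have $r_e\ne0$. So there is a set $B(s)$ of size at most $m/10$ such that

$$s_e=u_e^+-u_e^-\quad\text{and}\quad0\le u_e^\pm\le20/\delta\qquad\text{for all }e\notin B(s).\tag{2}$$

*Shattering.* Since $H(1/10)<0.47$, some set $B$ equals $B(s)$ for at least $2^{0.53m}$ vectors $s$. These vectors have at least $2^{0.43m}$ distinct restrictions to $[m]\setminus B$. Since $H(1/16)<0.34$, the restrictions shatter a set $J\subseteq[m]\setminus B$ with $|J|>m/16$.

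*Contradiction.* By (2), every $\sigma\in\{\pm1\}^J$ can be written as $u^+-u^-$, where $u^\pm$ are mixtures of $(f_e)_{e\in J}$ with entries at most $20/\delta$. Then

$$|J|=\langle\sigma,u^+\rangle+\langle-\sigma,u^-\rangle.$$

Averaging over $\sigma$ gives

$$|J|\le\frac{40}\delta\,\omega\big((f_e)_{e\in J}\big)\le\frac{40}\delta\sqrt{D|J|}.$$

Thus $\delta\le40\sqrt{D/|J|}<160\sqrt{D/m}=\delta$, a contradiction. ∎

*Proof of Theorem 5.* First let $X$ be finite. Put $M=25600^2D/\varepsilon^2$ and start with $w=(1,\dots,1)$.

While the current size $m_t$ exceeds $M$, apply Lemma 6 to the functions $w_ef_e$ with $w_e>0$, and replace $w_e$ by $w_e(1+z_e)$. The weights remain nonnegative, and $m_{t+1}\le\frac{39}{40}m_t$. At every $x$, the weighted sum changes by a factor in $[1-\delta_t,1+\delta_t]$, where $\delta_t=160\sqrt{D/m_t}$. Summing backwards from the last step,

$$\sum_t\delta_t\le\frac{160\sqrt{D/M}}{1-\sqrt{39/40}}\le12800\sqrt{D/M}=\varepsilon/2.$$

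The total factor therefore lies between $1-\varepsilon/2$ and $\exp(\varepsilon/2)\le1+\varepsilon$.

For infinite $X$, discard the functions that vanish identically. For each remaining $e$, choose $x_e$ with $f_e(x_e)>0$. For every finite $X'\subseteq X$ containing these points, the $\varepsilon$-sparsifiers on $X'$ of size at most $M$ form a nonempty compact set. These sets have the finite intersection property, so they have a common point. ∎

## 3. Sums of seminorms

Positive multiples of seminorms are seminorms. So Theorem 2 follows from Theorem 5, with $D=5n$, and the next proposition.

**Proposition 7.** Any seminorms $N_1,\dots,N_m$ on $\mathbb R^n$ satisfy $\omega(N)\le\sqrt{5nm}$.

If all the $N_e$ vanish there is nothing to prove. Otherwise, pass to the quotient by their common kernel, so that $\sum_eN_e$ is a norm.

There are finitely many sign vectors, and each mixture uses finitely many points. It therefore suffices to prove the bound for mixtures of points from an arbitrary finite set $X\subset\mathbb R^n\setminus\{0\}$. Enlarge $X$ so that $X=-X$ and $X$ spans $\mathbb R^n$.

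For $w\in\mathbb R^m$, with negative entries allowed, define

$$N_w=\sum_ew_eN_e,\qquad P(w)=\{y\in\mathbb R^n:\langle y,x\rangle\le N_w(x)\text{ for all }x\in X\}.$$

This is a bounded, possibly empty, polytope. Let $\Phi(w)$ be its volume. We use three immediate facts.

1. $\Phi(\rho w)=\rho^n\Phi(w)$ for $\rho>0$.
2. $\Phi(1,\dots,1)>0$.
3. If $\Phi(w)>0$, then $N_w\ge0$ on $X$. To see this, add the constraints for $x$ and $-x$.

The next lemma is a form of the classical derivative formula for volumes of parallel bodies. We prove it directly. Write $\mathbf 1_e$ for the $e$-th unit vector.

**Lemma 8.** The function $\Phi$ is convex in each coordinate separately.

*Proof.* Fix $w$ and $e$. It suffices to find $\Gamma$ such that

$$\Phi(w+t\mathbf 1_e)\ge\Phi(w)+t\Gamma\qquad\text{for all }t\in\mathbb R.\tag{3}$$

If $\Phi(w)=0$, take $\Gamma=0$.

Otherwise $P=P(w)$ is full-dimensional. For each facet $G_i$, choose a defining constraint $\langle y,x_i\rangle\le b_i$, where $x_i\in X$ and $b_i=N_w(x_i)$. These constraints alone define $P$. Put $h_i=N_e(x_i)$ and

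$$K=\{\xi:\langle\xi,x\rangle\le N_e(x)\text{ for all }x\in\mathbb R^n\}.$$

Since $N_e$ is a seminorm, $N_e(x)=\max_{\xi\in K}\langle\xi,x\rangle$. Choose $\xi_i\in K$ with $\langle\xi_i,x_i\rangle=h_i$. Then $\langle\xi_i,x_j\rangle\le h_j$ for all $j$. Let

$$I=\{i:h_i>0\},\qquad \Gamma=\sum_{i\in I}\operatorname{vol}_{n-1}(G_i)\,\frac{h_i}{\|x_i\|_2}.$$

Fix $t>0$. We prove (3) for $t$ and for $-t$.

*Increasing $w_e$.* The prisms $\operatorname{relint}(G_i)+(0,t]\xi_i$, for $i\in I$, lie in $P(w+t\mathbf 1_e)\setminus P$. Their volumes sum to $t\Gamma$.

They are pairwise disjoint. Indeed, let $y=q+\tau\xi_i$ with $q\in\operatorname{relint}(G_i)$ and $\tau>0$. For $j\in I$, the ratio $(\langle y,x_j\rangle-b_j)/h_j$ equals $\tau$ when $j=i$ and is strictly smaller otherwise. So $y$ determines $i$. Hence $\Phi(w+t\mathbf 1_e)\ge\Phi(w)+t\Gamma$.

*Decreasing $w_e$.* Let $y\in P\setminus P(w-t\mathbf 1_e)$. Some $x\in X$ satisfies $\langle y,x\rangle+tN_e(x)>N_w(x)$, so $y+t\xi\notin P$ for some $\xi\in K$. That point violates a facet constraint, so $\langle y,x_j\rangle+th_j>b_j$ for some $j$. As $y\in P$, this $j$ lies in $I$. Therefore

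$$\tau=\min_{j\in I}\frac{b_j-\langle y,x_j\rangle}{h_j}$$

lies in $[0,t)$. Let $i$ attain the minimum. The point $y+\tau\xi_i$ satisfies every facet constraint, with equality for $i$, so it lies in $G_i$.

Thus the prisms $G_i-[0,t]\xi_i$, for $i\in I$, cover $P\setminus P(w-t\mathbf 1_e)$. Hence $\Phi(w-t\mathbf 1_e)\ge\Phi(w)-t\Gamma$. ∎

*Proof of Proposition 7.* Let $\alpha=\Pr[\Phi(s)>0]$. We bound $\alpha$ by the hypercontractivity argument of [RR26]. Take $\rho=2^{-1/2}$. Lemma 8 and Jensen's inequality, applied one coordinate at a time, give

$$T_\rho\Phi(s)\ge\Phi(\rho s)=\rho^n\Phi(s).$$

Taking norms on $\{\pm1\}^m$, hypercontractivity and Hölder's inequality give

$$2^{-n/2}\|\Phi\|_2\le\|T_\rho\Phi\|_2\le\|\Phi\|_{3/2}\le\alpha^{1/6}\|\Phi\|_2.$$

By fact 2, $\|\Phi\|_2>0$. So $\alpha\ge8^{-n}$.

Let $R(s)$ be the supremum of $\langle-s,u\rangle$ over mixtures $u\in[0,1]^m$. Then $R\ge0$ and $\mathbb ER=\omega(N)$. Changing one sign changes $R$ by at most $2$.

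If $\Phi(s)>0$, fact 3 gives $\langle s,u\rangle\ge0$ for every mixture, so $R(s)=0$. By bounded differences,

$$8^{-n}\le\Pr[R=0]\le\exp\big(-\omega(N)^2/(2m)\big).$$

Hence $\omega(N)^2\le2nm\ln8\le5nm$. ∎

## 4. Hypergraphs and gadgets

### Proof of Theorem 1(a)

Let $f:2^V\to[0,\infty)$ be submodular with $f(\emptyset)=0$. Its Lovász extension $\hat f:\mathbb R^V\to\mathbb R$ is convex and positively homogeneous, and $\hat f(\mathbf 1_S)=f(S)$ [Lov83].

If $f$ is symmetric, then $\hat f(x)=\int_{\mathbb R}f(\{v:x_v>t\})\,dt$ is even, so it is a seminorm. This reduction is also used in [JLLS23].

If $f$ is monotone, then $\hat f$ is nondecreasing in each coordinate. So $x\mapsto\hat f(|x|)$, with absolute values taken coordinatewise, is a seminorm.

In both cases $f_e(S)=N_e(\mathbf 1_S)$ for a seminorm $N_e$ on $\mathbb R^n$. Theorem 2 applies. ∎

### Proof of Theorem 1(b)

The Lovász extension of a directed gadget need not be even. We use flows inside the gadget to obtain a seminorm on pairs of vertices. A lift to pairs was used for directed hyperedges in [KPS24].

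Let $\Pi$ be the set of ordered pairs of distinct vertices. Define $\chi_S\in\mathbb R^\Pi$ by $\chi_S(a,b)=\mathbf 1[a\in S,\ b\notin S]$.

**Lemma 9.** If $g_e$ has a gadget, there is a seminorm $N_e$ on $\mathbb R^\Pi$ with $N_e(\chi_S)=f_e(S)$ for all $S\subseteq V$.

*Proof.* Define

$$K_e=\{d\in[0,\infty)^\Pi:\langle d,\chi_S\rangle\le f_e(S)\text{ for all }S\},\qquad N_e(y)=\max_{d\in K_e}\langle d,|y|\rangle.$$

The set $K_e$ is compact and contains $0$. So $N_e$ is a seminorm, and $N_e(\chi_S)\le f_e(S)$.

For the reverse inequality, fix $S$. If $S$ does not split $e$, then $f_e(S)=0$ by (1). Otherwise, (1) and the max-flow min-cut theorem give a flow in the gadget from $e\cap S$ to $e\setminus S$ of value $f_e(S)$. Decompose it into paths, discarding cycles. Let $d(a,b)$ be the total flow on paths that start at $a$ and end at $b$. Then $\langle d,\chi_S\rangle=f_e(S)$.

It remains to check that $d\in K_e$. Take any $S'\subseteq V$ and any set $T$ of gadget vertices with $T\cap e=S'\cap e$. Every path that starts in $S'$ and ends outside $S'$ uses an arc leaving $T$. So $\langle d,\chi_{S'}\rangle$ is at most the capacity leaving $T$. Minimizing over $T$ gives $\langle d,\chi_{S'}\rangle\le f_e(S')$. ∎

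Theorem 2 in dimension $n(n-1)$ now gives the size bound.

A directed hyperedge of weight $c$ has the following variant of Lawler's gadget. Add auxiliary vertices $e'$ and $e''$. Add arcs of capacity $c$ from each tail vertex to $e'$, from $e'$ to $e''$, and from $e''$ to each head vertex. ∎

### Proof of Theorem 1(c)

Let $V=V_0\sqcup V_1\sqcup V_2$, with each part of size $k$. For every $(v,a,b)\in V_0\times V_1\times V_2$, include a unit-weight hyperedge with tail $\{v\}$ and head $\{a,b\}$. Let $w$ be an $\varepsilon$-sparsifier.

Fix $v\in V_0$ and define the $k\times k$ matrix $M_{ab}=w_{vab}-1$. For $A\subseteq V_1$ and $B\subseteq V_2$, the set $S=\{v\}\cup A\cup B$ cuts exactly the hyperedges $(v,a,b)$ with $(a,b)\notin A\times B$. So

$$\Big|\sum_{(a,b)\notin A\times B}M_{ab}\Big|\le\varepsilon k^2.$$

Comparing with the case $A=B=\emptyset$ shows that the sum of $M$ over any rectangle has absolute value at most $2\varepsilon k^2$.

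Splitting into four rectangles gives $|x^{\mathsf T}My|\le8\varepsilon k^2$ for all sign vectors $x,y$. Writing $M_a$ for row $a$, we get

$$\sum_a|\langle M_a,y\rangle|\le8\varepsilon k^2\qquad\text{for all }y\in\{\pm1\}^k.$$

Taking $y=(1,\dots,1)$ shows that at most $16\varepsilon k\le k/4$ rows have $\sum_bw_{vab}<k/2$. Averaging over $y$ and using Khintchine's inequality gives $\sum_a\|M_a\|_2\le12\varepsilon k^2$. So at most $k/4$ rows have $\|M_a\|_2>48\varepsilon k$.

At least $k/2$ rows remain. For each of them, the vector $(w_{vab})_b$ has sum at least $k/2$ and Euclidean norm at most $48\varepsilon k+\sqrt k\le49\varepsilon k$. By Cauchy–Schwarz it has at least $(98\varepsilon)^{-2}$ nonzero entries.

Summing over these rows and over $v$, the size of $w$ is at least $k^2/(2\cdot98^2\varepsilon^2)$. ∎

For a single $v$, the argument gives a lower bound of $\Omega(k/\varepsilon^2)$ for the seminorms $\max(|x_a|,|x_b|)$ on $\mathbb R^{V_1\cup V_2}$, even on $0/1$ vectors. On those vectors they are monotone submodular functions. They also define a set system of chain length at most $2k$, because each set is a union of rows and columns of $V_1\times V_2$. So Theorem 2, Theorem 3 and the monotone case of Theorem 1(a) are optimal as well. For set systems, such a lower bound is also in [BGP26].

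## 5. Set systems and subspaces of $L_p$

We now bound $\omega$ by representing a whole mixture with one random set from a class of small VC dimension.

**Lemma 10.** Let $\mathcal H\subseteq2^{[m]}$ have VC dimension at most $d$. Let $\kappa>0$, and let $G:[0,1]\to[0,1]$ satisfy $G(t')-G(t)\ge\kappa(t'-t)$ whenever $t\le t'$. Suppose that for every mixture $u\in[0,1]^m$ there is a random $H\in\mathcal H$ with

$$\Pr[e\in H]=G(u_e)\qquad\text{for all }e.$$

Then $\omega(f)=O(\kappa^{-1}\sqrt{dm})$.

*Proof.* The inverse of $G$ is $\kappa^{-1}$-Lipschitz and extends to $\mathbb R$ with the same constant. By contraction,

$$\omega(f)\le\kappa^{-1}\,\mathbb E\sup_u\sum_es_eG(u_e).$$

For fixed $s$ and $u$,

$$\sum_es_eG(u_e)=\mathbb E_H\sum_{e\in H}s_e\le\max_{H\in\mathcal H}\sum_{e\in H}s_e.$$

The VC bound finishes the proof. ∎

### Proof of Theorem 3

The case $\ell=0$ is trivial. Deleting elements does not increase chain length, and the weights $a_e$ are arbitrary. By Theorem 5, it therefore suffices to show $\omega(f)=O(\sqrt{\ell m})$.

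Let $\mathcal H$ consist of all finite unions, including the empty union, of sets

$$C\cap\{e:a_e\ge t\},\qquad C\in\mathcal C,\ t\ge0.$$

*The VC dimension of $\mathcal H$ is at most $\ell$.* Suppose $\mathcal H$ shatters $J=\{e_1,\dots,e_r\}$, ordered so that $a_{e_1}\le\dots\le a_{e_r}$. For each $i$, some member of $\mathcal H$ meets $J$ exactly in $\{e_i\}$. So does one of its constituent sets, say $C_i\cap\{e:a_e\ge t_i\}$. Thus $e_i\in C_i$. For $j>i$ we have $a_{e_j}\ge a_{e_i}\ge t_i$, which forces $e_j\notin C_i$. Hence $r\le\ell$.

*Representing a mixture.* Let $u_e=a_e\sum_j\lambda_j\mathbf 1[e\in C_j]$ with all $\lambda_j>0$. Take independent exponential variables $\tau_j$ with rates $\lambda_j$, and put

$$H=\bigcup_j\big(C_j\cap\{e:a_e\ge\tau_j\}\big).$$

Then

$$\Pr[e\notin H]=\prod_{j:\,e\in C_j}\exp(-\lambda_ja_e)=\exp(-u_e).$$

Apply Lemma 10 with $G(t)=1-\exp(-t)$ and $\kappa=\exp(-1)$. ∎

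**Corollary 11.**

- **(a)** In any weighted hypergraph on $n$ vertices, $O(n/\varepsilon^2)$ reweighted hyperedges preserve the total weight of split hyperedges for all partitions of $V$ simultaneously, with any number of parts.
- **(b)** In a linear code of dimension $k$ over any field, $O(k/\varepsilon^2)$ reweighted coordinates preserve all Hamming weights.
- **(c)** In a weighted matroid of rank $r$, $O(r/\varepsilon^2)$ reweighted elements preserve the weight of the complement of every flat.

Here "preserve" means within a factor $1\pm\varepsilon$. Part (c) removes the logarithm from the size of Quanrud's matroid quotient sparsifiers [Qua24].

*Proof.* We bound the chain length. In a chain, the unions $C_1\cup\dots\cup C_i$ strictly increase.

In (a), each such union is the set of hyperedges split by the common refinement of the first $i$ partitions. The number of parts increases at every step, so $\ell\le n-1$. In (b), the codewords of a chain form a triangular system and are linearly independent. In (c), the complements of the unions form a strictly decreasing chain of proper flats. ∎

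### Proof of Theorem 4

Positive weights can be absorbed into the vectors $v_e$. By Theorem 5, it suffices to show $\omega(f)=O(\sqrt{nm})$.

Let $\mathcal H$ consist of the sets $\{e:|\langle v_e,x\rangle|>1\}$ for $x\in\mathbb R^n$. Each is cut out by a union of two halfspaces, so $\mathcal H$ has VC dimension $O(n)$.

*Representing a mixture.* Absorbing the coefficients into the points, write $u_e=\sum_j|\langle v_e,x_j\rangle|^p$. Let $\gamma,\gamma_1,\gamma_2,\dots$ be independent symmetric $p$-stable variables, with $\mathbb E\exp(i\xi\gamma)=\exp(-|\xi|^p)$. Put

$$Z=\sum_j\gamma_jx_j,\qquad Y=|\gamma|^p.$$

By stability, $|\langle v_e,Z\rangle|^p$ has the same law as $u_eY$.

Let $\tau$ be an independent exponential variable of rate $1$. The set $H=\{e:|\langle v_e,Z\rangle|^p>\tau\}$ belongs to $\mathcal H$ almost surely, and

$$\Pr[e\in H]=G(u_e),\qquad\text{where }G(t)=1-\mathbb E\exp(-tY).$$

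This $G$ satisfies the hypothesis of Lemma 10 with $\kappa=\mathbb E[Y\exp(-Y)]$. It remains to bound $\kappa$ below independently of $p$.

*Upper tail of $Y$.* The standard truncation inequality for characteristic functions gives

$$\Pr[|\gamma|>2/t]\le\frac1t\int_{-t}^t\big(1-\exp(-|\xi|^p)\big)\,d\xi\le2t^p.$$

Taking $t^p=1/8$ and using $2^p\le4$ yields $\Pr[Y>32]\le1/4$.

*Lower tail of $Y$.* Let $g$ be a standard Gaussian independent of $\gamma$, let $c>0$, and put $r=c^{1/p}$. Computing $\mathbb E\exp(i\gamma g/r)$ in both orders gives the equality in

$$\Pr[Y\le c]\le2\,\mathbb E\exp\Big(-\frac{\gamma^2}{2r^2}\Big)=2\,\mathbb E\exp\Big(-\frac{|g|^p}c\Big)\le2\,\mathbb E\exp\Big(-\frac{\min(1,g^2)}c\Big).$$

The last expression does not depend on $p$ and tends to $0$ as $c\to0$. Fix an absolute $c>0$ for which it is at most $1/4$.

Then $\Pr[c<Y\le32]\ge1/2$, so $\kappa\ge\frac c2\exp(-32)$. Lemma 10 proves the first assertion.

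For a subspace of $L_p$, approximate a basis by simple functions. On the compact unit sphere of the subspace, $\|\cdot\|_p^p$ is then approximated uniformly, to any desired accuracy, by a finite sum $\sum_e|\langle v_e,x\rangle|^p$. Take an $(\varepsilon/2)$-sparsifier $w$ of this sum. The embedding is $x\mapsto(w_e^{1/p}\langle v_e,x\rangle)_{e:\,w_e>0}$. ∎

## 6. What remains open

These are existence theorems. For cuts, the linear program in Lemma 6 has exponentially many constraints, and I do not obtain a polynomial-time construction.

For arbitrary nonnegative submodular functions, Theorem 1(c) and [BCC+26] place the optimal size between $\Omega(n^2/\varepsilon^2)$ and $O(n^2\log n/\varepsilon^2)$. Theorem 1(b) closes this gap for functions with gadgets, but not in general. Spectral sparsification of hypergraphs is not addressed here.
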